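\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\Nbz}{\mathbb{N}_0}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Uniform multiplicity bounds for eigenvalues of annular membranes and plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the multiplicities of the eigenvalues of a planar annulus are bounded by an absolute constant, whatever the radii. This holds for the fixed membrane, the free membrane and the clamped plate. In higher dimensions we bound the number of degrees of spherical harmonics in an eigenspace, and for the fixed membrane in odd dimensions we find the optimal bound, which is two. The method also covers all rotation-invariant boundary conditions with algebraic coefficients on the disk. The proof rests on a Wronskian which is a polynomial in the order of the Bessel functions, and on a height argument showing that a solution of the Bessel recursion has boundedly many zeros.
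\end{abstract}

\section{Introduction and background}
\subsection{Vibrating membranes and plates with a hole}
Let $d\geq2$, $0<r<1$ and $\Omega=\{y\in\mathbb{R}^d: r<|y|<1\}$. We study the fixed membrane, the free membrane and the clamped plate:
\[
\begin{array}{llll}
\text{(D)}\quad & -\Delta u=\lambda u \text{ in }\Omega,\quad & u=0 & \text{on }\partial\Omega,\\
\text{(N)} & -\Delta u=\lambda u \text{ in }\Omega, & \partial_n u=0 & \text{on }\partial\Omega,\\
\text{(CP)} & \phantom{-}\Delta^2u=\lambda u \text{ in }\Omega, & u=\partial_nu=0 & \text{on }\partial\Omega.
\end{array}
\]
Each eigenspace is spanned by products of a radial function and a spherical harmonic. We call $l$ a \emph{degree of} $\lambda$ if a harmonic of degree $l$ occurs in the eigenspace of $\lambda$. Rotations force the multiplicity that comes from one degree. The question is how many degrees an eigenvalue can have.

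For the ball much is known. An eigenvalue of the fixed membrane has one degree. This is Bourget's hypothesis, proved by Siegel~\cite{siegel}. The free membrane was treated in~\cite{ashu,hs}. For the clamped disk Lvovsky and Mangoubi~\cite{lm} showed that there are at most three degrees. Mangoubi and Rosenblatt~\cite{mr} lowered this to two, in every dimension.

In the presence of a hole, different degrees do meet as $r$ varies, so the most one can ask for is a bound. For membranes, bounds by a power of $\lambda$ follow from the two-term Weyl laws of~\cite{gmww,gjwy}; see also the reference on annuli in~\cite[\S1.1]{mr}. We know of no earlier bound that is independent of $\lambda$ and valid for all~$r$.

\subsection{Common roots of cross-product Bessel functions}
For $\lambda>0$ put
\[ a=\lambda^{1/2}\ \text{ in (D) and (N)},\qquad a=\lambda^{1/4}\ \text{ in (CP)},\qquad b=ra,\qquad \nu=\tfrac d2-1 .\]
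In problem (D), for example, $l$ is a degree of $\lambda$ exactly when
\begin{equation}\label{eq:cross}
J_m(a)Y_m(b)-J_m(b)Y_m(a)=0,\qquad m=l+\nu .
\end{equation}
We thus ask how many cross-products can vanish at one point $(a,b)$. Our main result is

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $d\geq2$ and all $0<r<1$, every eigenvalue of {\rm(D)} or {\rm(CP)} has at most $C$ degrees, and every eigenvalue of {\rm(N)} has at most $C+d$ degrees.
\end{theorem}

In the plane each degree contributes at most four to the multiplicity. Hence

\begin{corollary}
The multiplicities of all eigenvalues of {\rm(D)}, {\rm(N)} and {\rm(CP)}, on all planar annuli, are bounded by one absolute constant.
\end{corollary}

We have not computed $C$. For the fixed membrane we also obtain explicit bounds.

\begin{theorem}\label{thm:sharp}
Let $\lambda$ be an eigenvalue of {\rm(D)}.
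\begin{itemize}
\item[(a)] If $d$ is odd, then $\lambda$ has at most two degrees, and only one if $r$ is algebraic. Two degrees do occur for suitable $r$ and $\lambda$.
\item[(b)] If $d$ is even, then $\lambda$ has at most four degrees, unless $r$ and $\lambda$ are both algebraic. In particular, a planar annulus with $r$ transcendental has no multiplicity above eight.
\end{itemize}
\end{theorem}

On the disk the method applies to equations of any order, with general boundary conditions.

\begin{theorem}\label{thm:disk}
Let $B_1,\dots,B_p$ be polynomials in two variables of degree at most $D$, with algebraic coefficients, and let $\lambda\neq0$. Consider the smooth solutions of $(-\Delta)^pu=\lambda u$ in the closed unit disk which satisfy $B_j(\partial_\rho,\partial_\phi)u=0$ on the circle for all $j$. If they form a finite-dimensional space, its dimension is bounded in terms of $p$ and $D$ alone.
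\end{theorem}

This includes the free and the simply supported round plates with algebraic Poisson ratio, and the polyharmonic Dirichlet problems.

The hardest case of Theorem~\ref{thm:main} depends on a bounded form of Bourget's hypothesis for arbitrary cylinder functions $c_1J_k+c_2Y_k$.

\begin{theorem}\label{thm:rec}
There is an absolute constant $C$ with the following property. Let $x\in\Cb^*$, and let $(Z_k)_{k\geq0}$ be a non-zero solution of $Z_{k+1}+Z_{k-1}=\frac{2k}{x}Z_k$, $k\geq1$. Then
\begin{itemize}
\item[(a)] $Z_k=0$ for at most $C$ values of $k$;
\item[(b)] for each $\nu\in\Nbz$, $\;xZ_{k+1}=(k-\nu)Z_k$ for at most $C$ values of $k\geq2\nu$.
\end{itemize}
\end{theorem}

\subsection{Relation to the trivial multiplicity conjecture}
It is conjectured in~\cite{mr} that every eigenvalue of the clamped ball has a single degree, and this is derived there from conjectures of Schanuel type. We do not prove that conjecture. We show that the unconditional part of the picture, a uniform bound, depends neither on the absence of a hole nor on the particular boundary conditions of the clamped disk.

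\subsection{Idea of proof of main Theorem~\ref{thm:main}}
The proofs for the ball have two steps. Many degrees force the argument of the Bessel functions to be algebraic, and the Siegel--Shidlovskii theory excludes algebraic arguments. Both steps break down for an annulus.

First, there are two arguments $a$ and $b$, which may satisfy an algebraic relation of any degree. In \S\ref{sec:trans} we replace elimination by a Wronskian. It is a polynomial of bounded degree in the order $m$, so it suffices to show that it does not vanish for one \emph{irrational} $m$. There we use Kolchin's group-theoretic method~\cite{kolchin}, as was done recently in~\cite{bkkp}.

Second, in even dimensions the cross-products involve $\log r$, and we cannot exclude that $a$ and $b$ are both algebraic. For membranes, the Siegel--Shidlovskii theory then shows only that all the degrees come from one solution of the Bessel recursion. This is where Theorem~\ref{thm:rec} enters. Many zeros force $x$ to be highly divisible by small primes, and force the heights of the ratios $Z_{k+1}/Z_k$ to be small on a long interval. An interpolation determinant in the manner of Laurent~\cite{laurent}, built with Fel'dman's binomial polynomials, shows that these two facts are incompatible. Other arithmetic arguments have recently been applied to common roots of Legendre polynomials in~\cite{deng,km}.

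\section{Bessel functions and their transfer matrices}
Let $\mu=0$ for even $d$ and $\mu=\frac12$ for odd $d$. A family of cylinder functions $Z_m=c_1J_m+c_2Y_m$ satisfies~\cite[\S3.9]{watson}
\begin{equation}\label{eq:rec}
Z_{m+1}+Z_{m-1}=\frac{2m}{x}Z_m,\qquad xZ_m'=mZ_m-xZ_{m+1}.
\end{equation}
For the column $\mathbf Z_m=(Z_m,\;xZ_{m+1})^{\top}$ this gives
\begin{equation}\label{eq:system}
x\mathbf Z_m'=\Lambda_m(x)\mathbf Z_m,\qquad \Lambda_m(x)=\begin{pmatrix}m&-1\\x^2&-m\end{pmatrix},
\end{equation}
and $\mathbf Z_{m+1}=\left(\begin{smallmatrix}0&1/x\\-x&2(m+1)/x\end{smallmatrix}\right)\mathbf Z_m$. Hence for $m\in\mu+\Nbz$ we have
\[\mathbf Z_m=T_m(x)\mathbf Z_\mu\qquad\text{with}\qquad T_m\in\SL(\Qb[x,x^{-1}]).\]
For complex $m$, let $\Phi_m$ be a fundamental matrix of~\eqref{eq:system} with determinant one. For $m\in\mu+\Nbz$ we take $\Phi_m=T_m\Phi_\mu$. Put
\[G_m=\Phi_m(a)\Phi_m(b)^{-1},\qquad \tilde G_m=\Phi_m(\mi a)\Phi_m(\mi b)^{-1},\]
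and $g=G_\mu$, $\tilde g=\tilde G_\mu$. Then
\begin{equation}\label{eq:G}
G_m=T_m(a)\,g\,T_m(b)^{-1},\qquad \tilde G_m=T_m(\mi a)\,\tilde g\,T_m(\mi b)^{-1}.
\end{equation}

\begin{lemma}\label{lem:secular}
Let $m=l+\nu$. Let $\ell_m\subset\Cb^2$ be the kernel of the row $\beta=(1,0)$ in {\rm(D)}, and of $\beta=(l,-1)$ in {\rm(N)}. Then $l$ is a degree of $\lambda>0$ if and only if
\[G_m\ell_m=\ell_m\ \text{ in {\rm(D)} and {\rm(N)}},\qquad \tr(G_m\tilde G_m^{-1})=2\ \text{ in {\rm(CP)}}.\]
\end{lemma}
\begin{proof}
For membranes the radial factor is $\rho^{-\nu}Z_m(a\rho)$. By~\eqref{eq:rec} the boundary conditions say that $\beta\mathbf Z_m=0$ at $a$ and $b$. For the plate the radial factor is $\rho^{-\nu}(Z_m(a\rho)-\tilde Z_m(\mi a\rho))$, with two cylinder functions. The conditions say that $\mathbf Z_m(x)=\tilde{\mathbf Z}_m(\mi x)$ at $x=a,b$. A non-zero solution exists exactly when $\det(G_m-\tilde G_m)=2-\tr(G_m\tilde G_m^{-1})$ vanishes.
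\end{proof}

Let $R_{m,m'}(x)$ be the value at $m'$ of the solution of the recursion in~\eqref{eq:rec} which equals $0$ at $m$ and $1$ at $m+1$. Every solution satisfies
\begin{equation}\label{eq:roll}
Z_{m'}=R_{m,m'}Z_{m+1}-R_{m+1,m'}Z_m\qquad(m'>m).
\end{equation}
These are the Lommel polynomials~\cite[\S9.61]{watson}. With $n=m'-m-1\geq0$,
\begin{equation}\label{eq:lommel}
R_{m,m'}(x)=\sum_{0\leq j\leq n/2}(-1)^j\binom{n-j}{j}\,(m+1+j)\cdots(m'-1-j)\,\Bigl(\frac2x\Bigr)^{n-2j},
\end{equation}
where the product has $n-2j$ consecutive factors.

\begin{lemma}\label{lem:simple}
For $0\leq m<m'$, all zeros of $R_{m,m'}$ as a polynomial in $2/x$ are simple.
\end{lemma}
\begin{proof}
We have $R_{m,m'}=\det(\frac2xW-A)$, where $W=\mathrm{diag}(m+1,\dots,m'-1)$ and $A$ is the adjacency matrix of a path. The zeros are the eigenvalues of the Jacobi matrix $W^{-1/2}AW^{-1/2}$.
\end{proof}

\section{A Wronskian which is polynomial in the order}\label{sec:trans}
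We use basic differential Galois theory~\cite{vdps} and two results of Kolchin~\cite{kolchin} (for the second see also~\cite[Prop.~1.8.2]{katz}).
\begin{itemize}
\item If $m\notin\frac12+\Zb$, the Galois group of~\eqref{eq:system} over $\Cb(x)$ is $\SL$.
\item A closed subgroup of $\SL^s$ which projects onto every factor is all of $\SL^s$, unless the adjoint representations of two factors become isomorphic on it.
\end{itemize}
The next lemma is an easy case of~\cite[\S3]{bkkp}. We include the proof.

\begin{lemma}\label{lem:galois}
Let $x_1,\dots,x_s$ be non-constant meromorphic functions with distinct squares on a compact Riemann surface $X$. Assume that $m$ is real and irrational, or that $m=0$ and all ratios $x_i/x_j$ are constant. Then the entries of the $\Phi_m(x_j)$ generate an extension of $\Cb(X)$ with Galois group $\SL^s$.
\end{lemma}
\begin{proof}
The group projects onto each factor, because $\SL$ is connected and $\Cb(X)/\Cb(x_j)$ is finite. Suppose that the adjoint systems of $x_i$ and $x_j$ are isomorphic, with $i\neq j$. At a pole of $x_j$ the exponential parts of the adjoint system are the polar parts of $0$ and $\pm2\mi x_j$. So $x_i$ and $x_j$ have the same poles, and $x_i/x_j=\pm1$ at each pole. If the ratio is constant, this is a contradiction.

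If $m$ is irrational, the adjoint monodromy at a zero of $x_j$ of order $e$ has the eigenvalues $1$ and $\exp(\pm4\pi\mi em)$, which determine $e$. So $x_i$ and $x_j$ also have the same zeros, with multiplicities, and the ratio is again constant.
\end{proof}

\begin{proposition}\label{prop:sep}
Let $x_1,\dots,x_s$ be transcendental numbers with distinct squares, and let $\mathcal U\subset\Cb$ be a $\Qbar$-vector space of dimension $N$. Call $m\in\mu+\Nbz$ \emph{exceptional} if some non-zero function on $\SL(\Cb)^s$, given by a polynomial of degree at most $D$ with coefficients in $\mathcal U$, vanishes at $(T_m(x_1),\dots,T_m(x_s))$. Then the number of exceptional $m$ is bounded in terms of $s$, $D$ and $N$.
\end{proposition}
\begin{proof}
Let $\mathcal P$ be the space of polynomial functions of degree at most $D$ on $\SL(\Cb)^s$. It is stable under translations.

\emph{Step 1: from numbers to functions.} Let $u_1,\dots,u_N$ be a basis of $\mathcal U$, and let $V$ be the Zariski closure over $\Qbar$ of the point $(x,u)\in(\Cb^*)^s\times\Cb^N$. No $x_j$ is constant on $V$, so $V$ has a second point at which every $x_j$ takes a different value. Join the two points by an irreducible curve in $V$~\cite[\S6]{mumford}, and let $X$ be its compact Riemann surface.

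From now on we regard $x_j$ and $u_i$ as functions on $X$, and $\mathcal U$ as the $\Cb$-span of the $u_i$. The $x_j$ are non-constant and have distinct squares. The equation which makes $m$ exceptional has coefficients in $\Qbar$, so it holds on all of $V$. Hence $f(T_m(x))\equiv0$ for some $f\in\mathcal U\otimes\mathcal P$, and $f\neq0$ because it is non-zero at the original point.

\emph{Step 2: passing to fundamental matrices.} We work on a small disk in $X$ with coordinate $z$, and write $\Phi_m$ for the tuple $(\Phi_m(x_j))_j$. Let $\mathcal U'$ be spanned by the products of elements of $\mathcal U$ with monomials of degree at most $D$ in the entries of $\Phi_\mu$. The function $Y\mapsto f(Y\Phi_\mu^{-1})$ is a non-zero element of $\mathcal U'\otimes\mathcal P$ which vanishes at $Y=\Phi_m$.

Let $e_1,\dots,e_n$ be a basis of $\mathcal U'\otimes\mathcal P$, viewed as functions of $(z,Y)$. Here $n$ is bounded in terms of $s$, $D$ and $N$. For exceptional $m$, the functions $e_i(z,\Phi_m)$ are linearly dependent over $\Cb$.

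\emph{Step 3: the Wronskian.} Consider the vector field
\[\mathcal D_m=\frac{\partial}{\partial z}+\sum_j\frac{x_j'}{x_j}\Bigl\langle\Lambda_m(x_j)Y_j,\frac{\partial}{\partial Y_j}\Bigr\rangle\]
and the determinant $w=\det(\mathcal D_m^{\,k-1}e_i)_{i,k\leq n}$. The Wronskian of the functions $e_i(z,\Phi_m)$ is the value of $w$ at $Y=\Phi_m$.

Right translation by a constant element of $\SL^s$ commutes with $\mathcal D_m$. It acts on the span of the $e_i$ with determinant one, since $\SL^s$ has no non-trivial characters. Therefore $w$ does not depend on $Y$. As $\mathcal D_m$ is affine in $m$, we see that $w$ is a polynomial in $m$ of degree at most $\binom n2$, whose coefficients are functions of $z$. It vanishes at every exceptional $m$. It remains to show that it is not the zero polynomial.

\emph{Step 4: an irrational order.} Let $m$ be real and irrational, and put $K=\Cb(X)(\Phi_\mu)$. By Lemma~\ref{lem:galois}, the Galois group of $K(\Phi_m)/K$ is a normal subgroup of $\SL^s$. Suppose that it is proper. Then it has trivial image in one of the quotients $\mathrm{PSL}_2$, say the $j$-th. This quotient is therefore also a quotient of the Galois group of $K/\Cb(X)$.

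Consider the monodromy along a loop going twice around a zero of $x_j$. On $K$ it is unipotent, because the monodromy of $\Phi_\mu$ at the origin has eigenvalues $\pm1$. In the $j$-th $\mathrm{PSL}_2$ it is semisimple and non-trivial, because $m$ is irrational. This is impossible.

So $\Phi_m$ is a generic point of $\SL^s$ over $K$. Since $\mathcal U'\subset K$, the $e_i(z,\Phi_m)$ are linearly independent over $\Cb$, and $w\neq0$ for this $m$.
\end{proof}

\section{Zeros of solutions of the Bessel recursion}
In this section we prove Theorem~\ref{thm:rec}. All implied constants are absolute. Put $t=x/2$, so that
\[Z_{k+1}+Z_{k-1}=\frac kt Z_k .\]
Call $k\geq1$ \emph{marked} if it satisfies the condition in (a), respectively (b). In case (a) set $\nu=0$. Suppose that $m_1<\dots<m_{s+1}$ are marked, with $s$ large, and put
\[M=m_s,\qquad w=M-m_1 .\]

\subsection{The size of $t$ at each place}
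Let $m<m'$ be marked. In case (a), put $I=\{m+1,\dots,m'-1\}$ and $c_k=k$. In case (b), put $I=\{m,\dots,m'\}$ and $c_k=k$, except that $c_m=(m-\nu)/2$ and $c_{m'}=(m'+\nu)/2$. Let $Z^*$ be the restriction of $Z$ to $I$, extended by zero. Then $Z^*\neq0$ and
\begin{equation}\label{eq:jacobi}
c_kZ_k^*=t\,(Z^*_{k-1}+Z^*_{k+1}),\qquad c_k\geq m/4\qquad(k\in I).
\end{equation}
The determinant of this system is a polynomial in $t$ with non-zero constant term, so $t$ is algebraic. After scaling, all $Z_k$ lie in $K=\Qb(t)$.

For a place $v$ of $K$, let $|\cdot|_v$ extend a standard absolute value of $\Qb$, and put $\omega_v=[K_v:\Qb_v]/[K:\Qb]$. The $\omega_v$ above a given place of $\Qb$ sum to one, and $\sum_v\omega_v\log|\xi|_v=0$ for $\xi\in K^*$.

Apply~\eqref{eq:jacobi} at an index where $|Z_k^*|_v$ is largest. For archimedean $v$, the pair $m_s,m_{s+1}$ gives
\begin{equation}\label{eq:arch}
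|t|_v\geq M/8 .
\end{equation}
If $v$ lies over a prime $p$ and $|t|_v<1$, we get $|c_k|_v<1$ for some $k\in I$. So $[m,m']$ contains an integer congruent to $0$ or $\pm\nu$ modulo $p$.

Among $m_1,\dots,m_s$ there are eight consecutive terms spanning an interval of length $P\leq16w/s$. They form four disjoint pairs, so this interval contains two distinct integers congruent modulo $p$. Thus
\begin{equation}\label{eq:smooth}
|t|_v\geq1\quad\text{whenever $v$ lies over a prime }p>P .
\end{equation}

For $v\mid p$ define
\[\eps_v=\max\Bigl(0,\ \log|1/t|_v-\frac{\log p}{p-1}\Bigr),\qquad \eps=\sum_{v\nmid\infty}\omega_v\eps_v .\]
Let $h(t)=\sum_v\omega_v\log^+|t|_v=\sum_v\omega_v\log^+|1/t|_v$ be the Weil height. By~\eqref{eq:arch}, \eqref{eq:smooth} and Mertens' theorem,
\[\log(M/8)\leq h(t)\leq\eps+\log P+O(1).\]
As $M\geq w\geq sP/16$, it follows that
\begin{equation}\label{eq:eps}
\eps\geq\log s-O(1).
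\end{equation}
In particular we may assume $\eps\geq1$. Put $E=w+P\eps$. Chebyshev's bound for the number $\pi(P)$ of primes up to $P$ gives
\begin{equation}\label{eq:E}
h(t)=O(E),\qquad \pi(P)\log M=O(E).
\end{equation}

\subsection{Small heights between marked indices}
Define
\[f_v(k)=\log\max(|Z_k|_v,|Z_{k+1}|_v),\qquad H(k)=\sum_v\omega_vf_v(k).\]
Thus $H(k)$ is the height of the point $(Z_k:Z_{k+1})$.

\begin{lemma}\label{lem:local}
Let $v\mid p$ with $p\leq P$. There is a function $F_v(k)=\max(\alpha-k\eps_v,\ \alpha'+k\eps_v)$, with $\alpha,\alpha'\in[-\infty,\infty)$, such that $f_v(k)=F_v(k)+O(\log M)$ for $0\leq k\leq M$.
\end{lemma}
\begin{proof}
Legendre's formula gives
\[p^{-j/(p-1)}\leq|j!|_v\leq pj\cdot p^{-j/(p-1)}\qquad(j\geq1).\]
Consider the matrix taking $(Z_0,Z_1)$ to $(Z_k,Z_{k+1})$. It has determinant one. By~\eqref{eq:roll} and~\eqref{eq:lommel} its entries are integer combinations of the numbers $j!\,t^{-j}$ with $j\leq k$. So the entries of this matrix and of its inverse have absolute value at most $M^2e^{k\eps_v}$. This proves the lemma if $\eps_v=0$.

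Let $\eps_v>0$. Then
\begin{equation}\label{eq:decay}
|t^j/j!|_v\leq e^{-j\eps_v}\qquad(j\geq0).
\end{equation}
Hence the Bessel series
\[\mathcal J_k=\sum_{j\geq0}(-1)^j\frac{t^j}{j!}\,\frac{t^{j+k}}{(j+k)!}\]
converges in $K_v$. It solves the recursion, with $|\mathcal J_0|_v=1$ and $|\mathcal J_k|_v\leq e^{-k\eps_v}$. A second solution is $\mathcal Y_k=R_{0,k}$, and both $|\mathcal Y_k|_v$ and $|\mathcal Y_{k+1}|_v$ are at most $M^2e^{k\eps_v}$. The determinant $\mathcal J_k\mathcal Y_{k+1}-\mathcal J_{k+1}\mathcal Y_k=\mathcal J_0$ is a unit.

Write $Z=c\mathcal J+c'\mathcal Y$, and put $\alpha=\log|c|_v$, $\alpha'=\log|c'|_v$. The ultrametric inequality gives $f_v\leq F_v+2\log M$. Cramer's rule gives
\[\alpha\leq f_v(k)+k\eps_v+2\log M,\qquad \alpha'\leq f_v(k)-k\eps_v,\]
which is the reverse bound.
\end{proof}

\begin{lemma}\label{lem:small}
We have $H(k)=O(E)$ for $m_1\leq k\leq M$.
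\end{lemma}
\begin{proof}
Above primes $p>P$ the function $f_v$ is constant, by~\eqref{eq:smooth}. At an archimedean place it changes by at most $\log9$ per step, by~\eqref{eq:arch}. The functions $F_v$ are convex. So by Lemma~\ref{lem:local} and~\eqref{eq:E}, on $[m_1,M]$ the function $H$ is within $O(E)$ of a convex function.

At the two ends, $(Z_k:Z_{k+1})$ equals $(0:1)$ in case (a) and $(2t:k-\nu)$ in case (b). Its height is $O(E)$ by~\eqref{eq:E}. Convexity gives the claim.
\end{proof}

\subsection{An interpolation determinant}
\begin{lemma}\label{lem:rank}
Let $A,B$ be polynomials of degree less than $n$. If $A(k)Z_k+B(k)Z_{k+1}=0$ for $2n+1$ consecutive values of $k$, then $A=B=0$.
\end{lemma}
\begin{proof}
The relations at $k$ and $k+1$ are two linear equations for the non-zero vector $(Z_k,Z_{k+1})$. Their determinant is
\[A(k)A(k+1)+\frac{k+1}{t}A(k)B(k+1)+B(k)B(k+1).\]
It has degree less than $2n$ and vanishes at $2n$ points, so it is zero. If one of $A,B$ is zero, so is the other.

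Otherwise $\varrho=-A/B$ satisfies $\varrho(k+1)+1/\varrho(k)=(k+1)/t$. The finite poles of the two terms on the left cancel, so $\varrho$ has as many finite zeros as finite poles. Then the left side is bounded at infinity, while the right side is not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Each $F_v$ is monotone on at least one half of $[m_1,M]$. So there are a half $\mathcal H$ and a set $S$ of places with $\eps_v>0$ such that $F_v$ is monotone on $\mathcal H$ for all $v\in S$, and
\[\sum_{v\in S}\omega_v\eps_v\geq\eps/2 .\]
Let $n=\lfloor w/20\rfloor$. Choose an integer $k_0$ with $[k_0-n,k_0+3n]\subset\mathcal H$, and put $b_j(k)=\binom{k-k_0}{j}$. By Lemma~\ref{lem:rank} we can choose $2n$ rows $k\in[k_0,k_0+2n]$ such that
\[\Delta=\det\bigl[\,b_j(k)Z_k\ \big|\ b_j(k)Z_{k+1}\,\bigr]\neq0 ,\]
where $j$ runs over $0,\dots,n-1$ in each block.

By the recursion, $Z_{k+1+j}$ is a combination of $Z_k$ and $Z_{k+1}$ whose coefficients are polynomials in $k$. The coefficient of $Z_{k+1}$ has leading term $(k/t)^j$, and the other has smaller degree. The same holds for $Z_{k-j}$, with the roles of $Z_k$ and $Z_{k+1}$ exchanged. Column operations therefore give
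\[\Delta=\Pi\cdot\det\bigl[\,b_j(k)Z_k\ \big|\ Z_{k+1+j}\,\bigr]=\Pi\cdot\det\bigl[\,Z_{k-j}\ \big|\ b_j(k)Z_{k+1}\,\bigr],\qquad \Pi=\prod_{j<n}\frac{t^j}{j!}.\]

Let $v\in S$. Use the first expression if $F_v$ decreases on $\mathcal H$, and the second if it increases. By Lemma~\ref{lem:local}, the entries of row $k$ then have absolute value at most $\exp(f_v(k)+O(\log M))$. With~\eqref{eq:decay} we obtain
\[\log|\Delta|_v\leq\sum_kf_v(k)-\binom n2\eps_v+O(n\log M).\]
At every other finite place $\log|\Delta|_v\leq\sum_kf_v(k)$, since the $b_j(k)$ are integers. At an archimedean place $\log|\Delta|_v\leq\sum_kf_v(k)+O(n^2)$, since $0\leq b_j(k)\leq4^n$.

The places in $S$ lie over primes $p\leq P$. The product formula, Lemma~\ref{lem:small} and~\eqref{eq:E} now give
\[\frac\eps2\binom n2\leq\sum_kH(k)+O\bigl(n\,\pi(P)\log M+n^2\bigr)=O(nE).\]
Hence $\eps w=O(w+P\eps)$. As $P\leq16w/s$, this means $\eps=O(1+\eps/s)$. For large $s$ this contradicts~\eqref{eq:eps}.
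\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
We first treat algebraic $a$ and $b$.

\begin{lemma}\label{lem:odd}
If $d$ is odd and $\lambda>0$ is an eigenvalue of {\rm(D)}, {\rm(N)} or {\rm(CP)}, then $a$ and $b$ are not both algebraic.
\end{lemma}
\begin{proof}
Suppose that they are. For half-integer $m$, the Hankel functions $J_m\pm\mi Y_m$ are, up to constant factors, $e^{\pm\mi x}$ times functions algebraic over $\Qb(x)$~\cite[\S3.4]{watson}.

For a membrane, let $\mathbf H=\mathbf J_m+\mi\mathbf Y_m$. The real vectors $\mathbf J_m(x)$ and $\mathbf Y_m(x)$ are independent for $x>0$, so $\beta\mathbf H(x)\neq0$. The boundary conditions say that $\beta\mathbf H(a)/\beta\mathbf H(b)$ is real. Then $e^{2\mi(a-b)}$ is algebraic, against Lindemann's theorem.

For the plate, the entries of $G_m$ are odd Laurent polynomials in $e^{\mi(a-b)}$, and those of $\tilde G_m^{-1}$ are Laurent polynomials in $e^{a-b}$. All coefficients are algebraic. By the Lindemann--Weierstrass theorem the two exponentials are algebraically independent. So $\tr(G_m\tilde G_m^{-1})=2$ would be an identity, although its left side is odd in the first variable.
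\end{proof}

For even $d$ we use the logarithmic solution of Bessel's equation, following Mahler~\cite{mahler}. Put
\[Q(x)=\sum_{n\geq1}(-1)^{n+1}\Bigl(1+\frac12+\dots+\frac1n\Bigr)\frac{(x/2)^{2n}}{n!^2}.\]
Then $J_0\log x+Q$ solves the equation of order zero, and we may take
\[\Phi_0(x)=F(x)U(\log x),\qquad F=\begin{pmatrix}J_0&-Q\\-xJ_0'&J_0+xQ'\end{pmatrix},\qquad U(\tau)=\begin{pmatrix}1&-\tau\\0&1\end{pmatrix}.\]

\begin{proposition}\label{prop:SS}
Let $\xi_1,\dots,\xi_s$ be non-zero algebraic numbers with distinct squares. Then the entries of $F(\xi_1),\dots,F(\xi_s)\in\SL(\Cb)$ generate a field of transcendence degree $3s$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:galois} the matrices $\Phi_0(\xi_jz)$ have Galois group $\SL^s$ over $\Cb(z)$. This group has no non-trivial quotient in common with the additive group. So together with $\log z$ they generate an extension of transcendence degree $3s+1$. Hence the entries of the $F(\xi_jz)$ have transcendence degree $3s$ over $\Cb(z)$.

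These entries are $E$-functions, and they satisfy a linear system over $\Qbar(z)$ whose only finite singularity is $0$. The Siegel--Shidlovskii theorem~\cite{shid} states that the values of such functions at a non-zero algebraic point have the same transcendence degree as the functions. We apply it at $z=1$.
\end{proof}

\begin{lemma}\label{lem:even}
Let $d$ be even and let $a,b$ be algebraic. Then $\lambda$ has at most $C$ degrees in {\rm(D)}, at most $C+\nu$ in {\rm(N)}, and at most one in {\rm(CP)}. Here $C$ is the constant of Theorem~\ref{thm:rec}.
\end{lemma}
\begin{proof}
With $L=\log(a/b)$ we have
\[g=F(a)U(L)F(b)^{-1},\qquad \tilde g=F(\mi a)U(L)F(\mi b)^{-1}.\]
Thus $F(a)$ is rational in $g$, $L$ and $F(b)$, and similarly for $F(\mi a)$. By Proposition~\ref{prop:SS}, the transcendence degree of $g$ is at least $6-4=2$, and that of $(g,\tilde g)$ is at least $12-7=5$.

\emph{Membranes.} Let $m-\nu$ be a degree. By Lemma~\ref{lem:secular} and~\eqref{eq:G}, $g$ maps the line $T_m(b)^{-1}\ell_m$ to the line $T_m(a)^{-1}\ell_m$. Both lines are defined over $\Qbar$. If two degrees gave different lines $T_m(b)^{-1}\ell_m$, then $g$ would lie in a coset of a one-dimensional torus, defined over $\Qbar$. This is impossible.

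So there is one vector $\mathbf Z_0\neq0$ with $T_m(b)\mathbf Z_0\in\ell_m$ for all degrees. Now apply Theorem~\ref{thm:rec} with $x=b$. In (N) there are only $\nu$ orders with $\nu\leq m<2\nu$.

\emph{The plate.} In view of~\eqref{eq:G}, the equation $\tr(G_m\tilde G_m^{-1})=2$ defines a subvariety $V_m$ of $\SL^2$ over $\Qbar$. It is isomorphic to the product of $\SL$ and the cone of unipotent matrices, so it is irreducible of dimension $5$. If it contains $(g,\tilde g)$, it is the Zariski closure of this point over $\Qbar$. So two degrees, with orders $m<m'$, would give $V_m=V_{m'}$.

Put $S=T_{m'}T_m^{-1}$. For each $G\in\SL$, the point of $V_m$ at which $G_m=\tilde G_m=G$ lies in $V_{m'}$. This means that
\[\tr(AGBG^{-1})=2\quad\text{for all }G,\qquad\text{where } A=S(\mi a)^{-1}S(a),\quad B=S(b)^{-1}S(\mi b).\]
The adjoint representation is irreducible, so $A$ or $B$ is scalar. Thus $S(\mi x)=\pm S(x)$ for some $x>0$.

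The lower right entry of $S$ is $R=R_{m,m'+1}$. If $m'=m+1$, then $R(\mi x)=-\mi R(x)\neq\pm R(x)$. Otherwise~\eqref{eq:lommel} has at least two terms. They alternate in sign at $x$ and have a common argument at $\mi x$, so $|R(x)|<|R(\mi x)|$. In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The eigenvalue $0$ of (N) has one degree, so let $\lambda>0$. By Lemmas~\ref{lem:odd} and~\ref{lem:even} we may assume that $a$ or $b$ is transcendental. Let $x_1,\dots,x_s$ be the transcendental numbers among $a,b$ for membranes, and among $a,b,\mi a,\mi b$ for the plate. Their squares are distinct. Let $\mathcal U$ be the $\Qbar$-span of the monomials of degree at most two in the entries of $g$ and $\tilde g$.

By Lemma~\ref{lem:secular} and~\eqref{eq:G}, each degree gives an equation of degree at most four in the entries of the $T_m(x_j)$. Its coefficients lie in $\mathcal U$, because $T_m$ has algebraic entries at an algebraic argument.

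This equation does not hold identically on $\SL^s$. For membranes, the reason is that $\SL$ acts transitively on lines. For the plate, changing the sign of one matrix changes the sign of the trace. So $m$ is exceptional in the sense of Proposition~\ref{prop:sep}, with $s$, $D$ and $N$ absolutely bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
Write $\lambda=x^{2p}$ and $x_j=e^{\pi\mi j/p}x$ for $1\leq j\leq p$. The $x_j$ have distinct squares. Fix a sign. For $m\in\Nbz$, the solutions with angular factor $e^{\pm\mi m\phi}$ are spanned by the $p$ functions $J_m(x_j\rho)e^{\pm\mi m\phi}$.

By~\eqref{eq:system}, the determinant of the boundary conditions is the value of a multilinear form $\Psi_m$ at the vectors $\mathbf J_m(x_j)=T_m(x_j)\mathbf J_0(x_j)$. The coefficients of $\Psi_m$ are polynomials in $m$ and $x$ over $\Qbar$, of bounded degree. If $\Psi_m=0$ for all $m$, the space of solutions is infinite-dimensional. Otherwise $\Psi_m=0$ for boundedly many $m$, and we discard these.

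If $x$ is algebraic, the coordinates of the $\mathbf J_0(x_j)$ are algebraically independent by Proposition~\ref{prop:SS}. So none of the remaining determinants vanishes. If $x$ is transcendental, boundedly many vanish by Proposition~\ref{prop:sep}. Here $\mathcal U$ is spanned by the monomials of bounded degree in $x$ and the coordinates of the $\mathbf J_0(x_j)$. Each $m$ and each sign contribute at most $p$ dimensions.
\end{proof}

\section{Explicit bounds for the fixed membrane}
\begin{lemma}\label{lem:gap}
Two consecutive integers cannot both be degrees of an eigenvalue of {\rm(D)}.
\end{lemma}
\begin{proof}
Suppose that real cylinder functions $Z_m$ and $\hat Z_{m+1}$ both vanish at $a$ and $b$. Let $Z_m$ have $k+1$ zeros in $[b,a]$. The zeros of $Z_m$ and $Z_{m+1}$ interlace~\cite[\S15.22]{watson}, so $Z_{m+1}$ has $k$ zeros in $[b,a]$, all interior. By Sturm's separation theorem $\hat Z_{m+1}$ has $k+1$ zeros in $[b,a]$. Then $\lambda$ is the $k$-th radial eigenvalue for both orders. But this eigenvalue increases strictly with the order.
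\end{proof}

Put $q_m=J_m/Y_m$. Then~\eqref{eq:cross} says that $q_m(a)=q_m(b)$ in $\mathbb P^1$. We have
\[J_mY_{m'}-J_{m'}Y_m=-\frac{2}{\pi x}R_{m,m'}.\]
As $t=x/2\to0^+$, the series for $J_m$ and $Y_m$ give, for $m\in\frac12\Nbz\setminus\{0,1\}$,
\begin{equation}\label{eq:q}
q_m=c_mt^{2m}\bigl(1-\gamma(m)t^2+o(t^2)\bigr),\qquad \gamma(m)=\frac1{m-1}+\frac1{m+1},\quad c_m\neq0 .
\end{equation}
Also $q_1\asymp t^2$ and $|q_0|\asymp1/|\log t|$. Hence $q_{m'}/q_m=o(t^2)$ whenever $m'\geq m+2$.

Let $m_1<m_2<\cdots$ be orders in $\mu+\Nbz$ with gaps at least two. We abbreviate $R_{m_i,m_j}$ to $R_{ij}$.

\begin{lemma}\label{lem:lur-odd}
Let $\mu=\frac12$ and $\varphi_{ij}=(q_{m_i}-q_{m_j})/(1+q_{m_i}q_{m_j})$. Then $\varphi_{ij}\in\Qb(x)$, and $\Qb(\varphi_{12},\varphi_{23})=\Qb(x)$.
\end{lemma}
\begin{proof}
By the formulas for Hankel functions of half-integer order, $\frac{\pi x}{2}(J_{m_i}J_{m_j}+Y_{m_i}Y_{m_j})$ is a polynomial in $1/x$ over $\Qb$. The function $\varphi_{ij}$ is $-R_{ij}$ divided by this polynomial. By Lemma~\ref{lem:simple}, its zeros in $\mathbb P^1\setminus\{0\}$ are simple.

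By L\"uroth's theorem the field is $\Qb(\psi)$ for some $\psi$ with $\psi(0)=0$. Let $e$ be the order of this zero. It divides the order at $0$ of every non-zero element of the field. Near $0$ we have $\varphi_{12}=q_{m_1}(1+o(t^2))$ and $\varphi_{23}=q_{m_2}(1+o(t^2))$. So $e$ divides the odd number $2m_1$. Moreover, by~\eqref{eq:q},
\[\frac{\varphi_{12}^{2m_2}}{\varphi_{23}^{2m_1}}=c\bigl(1+c't^2+o(t^2)\bigr),\qquad c'=4m_1m_2\Bigl(\frac1{m_2^2-1}-\frac1{m_1^2-1}\Bigr)\neq0 .\]
So $e$ divides $2$ as well, and $e=1$.

It follows that $\varphi_{23}$ vanishes to order at least $2m_2>1$ at every zero of $\psi$. Hence $\psi$ has no zero other than $0$, and it has degree one.
\end{proof}

\begin{lemma}\label{lem:lur-even}
Let $\mu=0$. The cross-ratios
\[\chi_1=\frac{R_{12}R_{34}}{R_{13}R_{24}},\qquad \chi_2=\frac{R_{23}R_{45}}{R_{24}R_{35}}\]
of $q_{m_1},\dots,q_{m_4}$ and of $q_{m_2},\dots,q_{m_5}$ generate the field $\Qb(x^2)$.
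\end{lemma}
\begin{proof}
Both functions are even, so they generate $\Qb(\psi)$ for some $\psi\in\Qb(x^2)$ with $\psi(0)=0$. Put $n_1=m_3-m_2$ and $n_2=m_4-m_3$. Near $0$,
\[\chi_1=\frac{q_{m_3}}{q_{m_2}}\bigl(1+o(t^2)\bigr),\qquad \chi_2=\frac{q_{m_4}}{q_{m_3}}\bigl(1+o(t^2)\bigr).\]
By~\eqref{eq:q}, $\chi_1^{n_2}/\chi_2^{n_1}=c(1+c't^2+o(t^2))$, where
\[c'=n_1\bigl(\gamma(m_4)-\gamma(m_3)\bigr)-n_2\bigl(\gamma(m_3)-\gamma(m_2)\bigr).\]
This is positive, because $\gamma$ is strictly convex on $(1,\infty)$. So, as a function of $x^2$, $\psi$ has a simple zero at $0$. It follows that at every zero of $\psi$ the function $\chi_2$ vanishes, and $\chi_1$ vanishes to order at least $n_1\geq2$.

At infinity $\chi_1$ has order at most one in $x^{-2}$, by Lemma~\ref{lem:simple}. At a point $x_0\neq0,\infty$, a multiple zero of $\chi_1$ requires $R_{34}(x_0)=0$. The solutions vanishing at $m_3$ and at $m_4$ are then proportional. So $R_{23}$ and $R_{24}$ vanish at $x_0$ together or not at all, and the same holds for $R_{35}$ and $R_{45}$. By Lemma~\ref{lem:simple}, $\chi_2(x_0)\neq0$.

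Thus $\psi$ has no further zero, and it has degree one in $x^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Lemma~\ref{lem:gap}, the orders belonging to the degrees of $\lambda$ have gaps at least two.

(b) Suppose that there are five degrees and that one of $a,b$ is transcendental. At that point the $R_{ij}$ do not vanish, so the five points $q_{m_i}(a)=q_{m_i}(b)$ are distinct. Hence $\chi_1(a)=\chi_1(b)$ and $\chi_2(a)=\chi_2(b)$. These values are transcendental, so both $a$ and $b$ are. Lemma~\ref{lem:lur-even} now gives $a^2=b^2$, which is false.

(a) By Lemma~\ref{lem:odd}, one of $a,b$ is transcendental. If there are three degrees, then $\varphi_{12}$ and $\varphi_{23}$ take the same values at $a$ and at $b$. As before both numbers are transcendental, and Lemma~\ref{lem:lur-odd} gives $a=b$, which is false.

If $r$ is algebraic and there are two degrees, then $a$ is a root of $\varphi_{12}(x)=\varphi_{12}(rx)$. This equation is not an identity, since $\varphi_{12}\sim cx^{2m_1}$ at $0$. So $a$ and $b$ are algebraic, against Lemma~\ref{lem:odd}.

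It remains to exhibit two degrees. Let $\lambda_{l,k}(r)$ be the $k$-th eigenvalue of degree $l$. It is the $k$-th Dirichlet eigenvalue of $-d^2/d\rho^2+(m^2-\frac14)\rho^{-2}$ on $(r,1)$, and it is continuous in $r$. Fix $l$ so large that $\lambda_{l,1}(\frac12)>\lambda_{0,2}(\frac12)$. As $r\to1$ we have $\lambda_{l,k}(r)=k^2\pi^2(1-r)^{-2}+O(1)$, so the inequality is eventually reversed. Hence $\lambda_{l,1}(r)=\lambda_{0,2}(r)$ for some $r$.
\end{proof}

\end{document}
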